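\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pom}{{\partial\Omega}}
\newcommand{\ee}{{\mathbf e}}

\begin{document}

\title[Rectifiability of harmonic measure without singular integrals]{Absolutely continuous harmonic measure is rectifiable: a proof without singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof of a theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg: if the harmonic measure $\omega$ of a domain in $\R^{n+1}$, $n\geq1$, is absolutely continuous with respect to $\HH^n$ on a set $E$ of finite $\HH^n$ measure, then $\omega|_E$ is rectifiable. The proof uses textbook facts on measures and subharmonic functions, and one projection onto a convex set in a Hilbert space. It needs neither Riesz transforms nor stopping times, and it is the same in all dimensions.
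\end{abstract}

\maketitle

\section{Introduction and notation}
\label{intro}

Throughout, $\Omega\subsetneq\R^{n+1}$ is open and connected, and $\omega=\omega^p$ is its harmonic measure with pole $p\in\Omega$. For unbounded $\Omega$ it is defined by exhaustion, and any mass at infinity is discarded.

By a \emph{Lipschitz graph} we mean a rotated copy of the graph of a Lipschitz function $\R^n\to\R$. A Radon measure is $n$-\emph{rectifiable} if it vanishes outside a countable union of Lipschitz graphs.

Our purpose is to give an elementary proof of the following result, announced in \cite{note} and proved in detail in \cite{full}.

\begin{theorem}
\label{main}
Let $n\geq1$, and let $\Omega$ and $\omega$ be as above. Suppose that $E$ is a Borel set of finite or $\sigma$-finite $\HH^n$ measure and that $\omega|_E\ll\HH^n|_E$. Then $\omega|_E$ is $n$-rectifiable.
\end{theorem}

In particular, if the two measures have the same null sets in $E$, then $E$ is an $n$-rectifiable set.\footnote{The finiteness of $\HH^n(E)$ is assumed in the abstract of \cite{note} and in \cite[Theorem 1.1]{full}, and is implicit in \cite[Theorem 1.1]{note}. Some such assumption is necessary. In Wolff's example \cite{W} the set where $\omega$ has zero $n$-density has positive harmonic measure (see \cite[Section 1]{LT}), and the restriction of $\omega$ to it vanishes on all sets of finite $\HH^n$ measure.}

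That rectifiability implies absolute continuity, under suitable connectivity assumptions, is a theme going back to F.\ and M.\ Riesz; see Dahlberg \cite{Da}, Bishop--Jones \cite{BJ} and David--Jerison \cite{DJ}. Theorem \ref{main} is a converse with no such assumptions, and it settled a conjecture from \cite{Bi}. Its original proof has three stages. A stopping time on the David--Mattila lattice \cite{DM}, together with Bourgain's lemma, bounds the maximal Riesz transform of $\omega$ on a piece of $E$. The non-homogeneous $Tb$ theorem \cite{NTrV} then gives $L^2$ boundedness on a smaller piece. Finally, rectifiability comes from the solution of the David--Semmes problem in codimension one by Nazarov, Tolsa and Volberg \cite{NToV1}, \cite{NToV2}. The account in the recent survey \cite{To} also goes through the Riesz transform, and we know of no earlier proof that avoids it. Hofmann, Le, Martell and Nystr\"om \cite{HLMN}, building on Lewis--Vogel \cite{LV}, do obtain rectifiability by PDE methods, but they assume Ahlfors regularity and a scale invariant form of absolute continuity.

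None of these results is used below. We work directly with the Green function, and we need only that it is nonnegative and subharmonic away from the pole. For a measure $\sigma$ write $\theta^*_\sigma(x)=\limsup_{r\to0}r^{-n}\sigma(B(x,r))$. Theorem \ref{main} will follow from a local statement.

\begin{theorem}
\label{sub}
Let $u\geq0$ be subharmonic in an open set $U\subset\R^{n+1}$, $n\geq 1$, and let $\sigma=\Delta u$. Then the restriction of $\sigma$ to
$$S=\{x\in U:\ u(x)=0,\ 0<\theta^*_\sigma(x)<\infty\}$$
is $n$-rectifiable.
\end{theorem}

Here is the plan. After rescaling at a typical point of $S$, nearly all of $\Delta u$ lies on a compact set $K$ such that $u\leq\dist(\cdot,K)$. Hang a narrow cone from each point of $K$, and let $\Gamma$ be the upper envelope of these cones. The main step, Lemma \ref{key}, shows that a definite amount of $\Delta u$ lies on or above the Lipschitz graph $\Gamma$. No point of $K$ lies strictly above $\Gamma$, so $K\cap\Gamma$ has positive measure. To prove the lemma we solve an obstacle problem, which produces a measure $\mu$ on the contact set. Since the energy is translation invariant, the obstacle cannot be increasing in the vertical direction on $\mu$-average. We design it to be increasing except at points where $\mu$ can be compared with $\Delta u$, and so these points carry a definite part of $\mu$.

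Several ingredients are borrowed. Envelopes of cones are used to find Lipschitz graphs in \cite{DJ} and \cite{Ba}. Inequality \eqref{force} is a variational form of the Rellich identity, which Jerison and Kenig \cite{JK} applied to harmonic measure. Auxiliary extremal measures, for a different functional, are central in \cite{ENV} and \cite{NToV1}. The barrier in Section \ref{cones} is Hopf's, and we compare masses as in the comparison principle of Bedford and Taylor \cite{BT}. Badger and Jain \cite{BaJ}, in their work on the dimension of harmonic measure, also pass to general nonnegative subharmonic functions, and their Lemma 2.2 is a Gaussian analogue of \eqref{growth}.

We end the section with notation and the classical facts that will be used. We write $y=(y',y_{n+1})\in\R^n\times\R$ and $\ee=(0,\dots,0,1)$. Balls are open, and $\|\mu\|$ is the total mass of a measure $\mu$. Subharmonic functions are upper semicontinuous, and $\Delta u(A)$ is the mass that the Riesz measure $\Delta u$ gives to $A$. If $u\geq 0$ is subharmonic near $\overline{B(x,r)}$, Jensen's formula reads
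\begin{equation}
\label{jensen}
\frac1{\HH^n(\partial B(x,r))}\int_{\partial B(x,r)}u\,d\HH^n=u(x)+c_n\int_0^r\frac{\Delta u(B(x,t))}{t^n}\,dt ,
\end{equation}
with $c_n>0$. Replacing $u$ in $B(x,r)$ by the Poisson integral of its boundary values gives a subharmonic function $\widetilde u\geq u$, its \emph{Poisson modification}. See \cite[Chapters 3 and 4]{AG}.

From measure theory we need the Besicovitch density theorem \cite[Corollary 2.14]{Ma} and the following consequence of \cite[Theorem 6.9]{Ma}. If $\sigma$ is a finite Radon measure and $E$ has $\sigma$-finite $\HH^n$ measure, then
\begin{equation}
\label{dens}
\HH^n(\{\theta^*_\sigma=\infty\})=0\qquad\text{and}\qquad\sigma(E\cap\{\theta^*_\sigma=0\})=0 .
\end{equation}

\section{Riesz measures, obstacles}
\label{tools}

We start with two standard tools, and include their proofs.

\begin{lemma}
\label{mass}
If $u$ and $v$ are subharmonic in an open set $U$ and agree outside a compact set $F\subset U$, then $\Delta u(F)=\Delta v(F)$.
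\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(U)$ equal to $1$ near $F$. The two Riesz measures agree on $U\setminus F$, so $\Delta u(F)-\Delta v(F)=\int(u-v)\Delta\chi\,dy=0$.
\end{proof}

The second is the solution of the obstacle problem (cf.\ \cite{KS}). The zero order term is there so that the plane needs no separate treatment.

\begin{lemma}
\label{obstacle}
Let $\eta>0$, and let $f\leq1$ be a Lipschitz function on $\R^{n+1}$ such that $\{f\geq0\}$ is compact. There is a Lipschitz function $V$ with $f_+\leq V\leq1$ such that $\mu=\eta V-\Delta V$ is a positive measure supported in the compact set $\{V=f\}$. Moreover, $\|\mu\|\geq\eta\int f_+^2\,dy$, and
\begin{equation}
\label{force}
\int\bigl(f(y+z)-f(y)\bigr)\,d\mu(y)\leq0\qquad\text{for all }z\in\R^{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
Give $H^1=H^1(\R^{n+1})$ the inner product $\langle v,\varphi\rangle=\int(\nabla v\cdot\nabla\varphi+\eta v\varphi)\,dy$. The set $\CC=\{v\in H^1:v\geq f\text{ a.e.}\}$ is closed and convex, and contains $f_+$. Let $V$ be its unique element of least norm, so that $\langle V,v-V\rangle\geq0$ for all $v\in\CC$. Truncating $V$ at the levels $0$ and $1$ keeps it in $\CC$ and does not increase the norm. Hence $f_+\leq V\leq1$. Also $\langle V,\varphi\rangle\geq0$ for every nonnegative $\varphi\in H^1$, so $\mu$ is a positive Radon measure.

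Let $L$ be the Lipschitz constant of $f$. Put $V_z=V(\cdot+z)$ and $\varphi=(V-V_z-L|z|)_+\in H^1$. Since $V-\varphi=\min(V,V_z+L|z|)\in\CC$, we have $\langle V,\varphi\rangle\leq0$. Since $\varphi\geq0$, we have $\langle V_z,\varphi\rangle\geq0$. Thus $\langle\varphi,\varphi\rangle\leq\langle V-V_z,\varphi\rangle\leq0$. So $\varphi=0$ for every $z$, which means that $V$ is $L$-Lipschitz.

In the open set $\{V>f\}$ we may perturb $V$ by small test functions of either sign, so $\mu$ vanishes there. Hence $\supp\mu\subset\{V=f\}\subset\{f\geq0\}$ is compact. By cutting off and mollifying, $\int\varphi\,d\mu=\langle V,\varphi\rangle$ for all continuous $\varphi\in H^1$. As $V_z$ and $V$ have the same norm, the Cauchy--Schwarz inequality gives
$$\int f(\cdot+z)\,d\mu\leq\int V_z\,d\mu=\langle V,V_z\rangle\leq\langle V,V\rangle=\int V\,d\mu=\int f\,d\mu .$$
This is \eqref{force}. Finally, $\|\mu\|\geq\int V\,d\mu=\langle V,V\rangle\geq\eta\int f_+^2\,dy$.
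\end{proof}

\section{Cones and a barrier. The estimate of $\Delta u$ above a Lipschitz graph}
\label{cones}

For $0<\rho<1$ consider the open cylinder $Q$ and its top $T$:
$$Q=\{|y'|<\rho,\ |y_{n+1}|<1\},\qquad T=\{|y'|\leq\rho,\ y_{n+1}=1\}.$$

\begin{lemma}
\label{key}
Let $K\subset\overline Q$ be compact, with $0\in K$. Let $u$ be subharmonic in a neighborhood of $\overline Q$, and suppose that
$$0\leq u\leq\dist(\cdot,K)\ \text{ on }\overline Q,\qquad u\geq\rho\ \text{ in a neighborhood of }T.$$
Then there is a Lipschitz graph $\Gamma$ such that
$$\Delta u(Q\setminus K)+\Delta u(K\cap\Gamma)\geq c ,$$
where $c>0$ depends only on $n$ and $\rho$.
\end{lemma}

\begin{proof}
\emph{The barrier.} Set
$$g(y)=y_{n+1}-\frac{2|y'|^2}{\rho^2},\qquad A=1+\frac{4n}{\rho^2},\qquad\Phi=\frac\rho2\,e^{-A}\Bigl(e^{Ag}-\frac12\Bigr).$$
Then $\Phi(0)>0$. We have $g\leq1$ on $\overline Q$ and $g\leq-1$ on $\partial Q\setminus T$. From $|\nabla g|\geq1$ and $\Delta g=1-A$ we get $\Delta e^{Ag}\geq Ae^{Ag}=\partial_{n+1}e^{Ag}$. So we can fix $\eta=\eta(n,\rho)\in(0,\rho/4)$ such that
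\begin{equation}
\label{barrier}
\Phi\leq\frac\rho2\ \text{ and }\ \Delta\Phi\geq\partial_{n+1}\Phi\geq2\eta\ \text{ on }\overline Q,\qquad\Phi\leq-3\eta\ \text{ on }\partial Q\setminus T.
\end{equation}

\emph{The cones.} Define the Lipschitz functions
$$N(z)=|z'|+\max(z_{n+1},\eta z_{n+1}),\qquad\psi(y)=\min_{x\in K}N(y-x).$$
Since $N(z)$ has the same sign as $z_{n+1}+|z'|/\eta$, the set $\Gamma=\{\psi=0\}$ is the graph of the Lipschitz function $y'\mapsto\max_{x\in K}(x_{n+1}-|y'-x'|/\eta)$. As $\psi\leq0$ on $K$, it suffices to prove that
\begin{equation}
\label{goal}
\Delta u(Q\cap\{\psi\geq0\})\geq c .
\end{equation}

Directly from the definition, for $y\in\overline Q$ and $t>0$,
\begin{equation}
\label{psi}
-2\eta\leq\psi(y)\leq N(y),\qquad\psi(y+t\ee)\leq\psi(y)+t .
\end{equation}
Let $x\in K$ attain the minimum that defines $\psi(y)$. If $x_{n+1}\leq y_{n+1}$, then $\psi(y)\geq|y-x|\geq u(y)$. In particular, $\psi\geq\rho$ on $T$. If $x_{n+1}>y_{n+1}$, then $N(y+t\ee-x)=\psi(y)+\eta t$ for small $t>0$. Therefore
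\begin{equation}
\label{slow}
\psi(y)<u(y)\quad\Longrightarrow\quad\psi(y+t\ee)\leq\psi(y)+\eta t\ \text{ for all small }t>0 .
\end{equation}

\emph{The contact measure.} Let $f=\Phi-\psi$ on $\overline Q$. The bounds above give $f\leq1$ on $\overline Q$ and $f<0$ on $\partial Q$. Extend $f$ to $\R^{n+1}$ by composing it with the nearest point projection onto the convex set $\overline Q$. The extension is Lipschitz, and negative outside $Q$. Let $V$ and $\mu$ be given by Lemma \ref{obstacle}. Then $\supp\mu\subset Q$, and by \eqref{psi},
$$\|\mu\|\geq\eta\int_Q(\Phi-N)_+^2\,dy=:c_1 .$$
The constant $c_1$ depends only on $n$ and $\rho$, and it is positive because $\Phi(0)>0=N(0)$.

By \eqref{barrier}, \eqref{psi} and \eqref{slow}, at every $y\in Q$,
$$\liminf_{t\downarrow0}\frac{f(y+t\ee)-f(y)}t\geq
\begin{cases}
\eta&\text{if }u(y)>\psi(y),\\
\eta-1&\text{if }u(y)\leq\psi(y).
\end{cases}$$
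These difference quotients are uniformly bounded, and their integrals against $\mu$ are nonpositive by \eqref{force}. Fatou's lemma yields
\begin{equation}
\label{lower}
\mu(\{u\leq\psi\})\geq\eta\|\mu\|\geq\eta c_1 .
\end{equation}

\emph{The comparison.} Consider the continuous function $w=\Phi-V$ on $\overline Q$. It satisfies
$$w\leq\min(\Phi,\psi),\qquad w=\psi\ \text{ on }\supp\mu,\qquad\Delta w=\Delta\Phi-\eta V+\mu\geq\mu\ \text{ in }Q.$$
In particular $w$ is subharmonic in $Q$. For $0<\delta<\eta$ put
$$v=\max(u,w+\delta),\qquad O=\{y\in Q:\ u(y)<w(y)+\delta\}.$$
The function $v$ is subharmonic in $Q$. The set $O$ is open, since $u$ is upper semicontinuous, and it contains $\{u\leq\psi\}\cap\supp\mu$. Near $T$ we have $w+\delta<\rho\leq u$, and near $\partial Q\setminus T$ we have $w+\delta<0\leq u$. So $\overline O$ is a compact subset of $Q$. Also $\psi\geq w\geq-\delta$ on $\overline O$, because $u\geq0$. Now $v=w+\delta$ in $O$ and $v=u$ outside $O$, so \eqref{lower} and Lemma \ref{mass} give
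$$\eta c_1\leq\mu(O)\leq\Delta v(O)\leq\Delta v(\overline O)=\Delta u(\overline O)\leq\Delta u(Q\cap\{\psi\geq-\delta\}).$$
Since $\Delta u(Q)<\infty$, letting $\delta\downarrow0$ proves \eqref{goal} with $c=\eta c_1$.
\end{proof}

\section{Harmonic measure: its Green function and its rectifiability}
\label{end}

It remains to find a location and a scale at which Lemma \ref{key} applies.

\begin{proof}[Proof of Theorem \ref{sub}]
The statement is local, so we may assume that $\sigma$ is finite. Among the countable unions of Lipschitz graphs choose one, $R$, that maximizes $\sigma(S\cap R)$. Then $S\setminus R$ meets every Lipschitz graph in a $\sigma$-null set. Suppose, for a contradiction, that $\sigma(S\setminus R)>0$. Since $\theta^*_\sigma<\infty$ on $S$, there are a compact set $F\subset S\setminus R$ with $\sigma(F)>0$ and constants $M,r_0>0$ such that
$$B(x,t)\subset U\quad\text{and}\quad\sigma(B(x,t))\leq Mt^n\qquad\text{for }x\in F,\ 0<t<2r_0.$$

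Let $x\in F$ and $0<r=|y-x|<r_0$. The value $u(y)$ is at most the mean of $u$ over $B(y,r)$, and so at most $2^{n+1}$ times its mean over $B(x,2r)$. The latter mean is at most $2c_nMr$, by \eqref{jensen} and because $u(x)=0$. After multiplying $u$ by a positive constant, we thus have
\begin{equation}
\label{growth}
u(y)\leq\tfrac13|y-x|\qquad\text{for }x\in F,\ |y-x|<r_0 .
\end{equation}

By the Besicovitch density theorem there is $x_0\in F$ such that
\begin{equation}
\label{small}
\sigma(B(x_0,r)\setminus F)=o\bigl(\sigma(B(x_0,r))\bigr)=o(r^n)\qquad\text{as }r\to0.
\end{equation}
By \eqref{jensen}, the mean of $u$ over $\partial B(x_0,2r)$ is at least $c_n2^{-n}r^{1-n}\sigma(B(x_0,r))$. As $\theta^*_\sigma(x_0)>0$, there are $b>0$ and points $y_j\to x_0$ with $u(y_j)\geq br_j$, where $r_j=|y_j-x_0|>0$. Let $P_j$ be a similarity of ratio $r_j$ with $P_j(0)=x_0$ and $P_j(\ee)=y_j$. For large $j$ define
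$$u_j=r_j^{-1}\,u\circ P_j\ \text{ on }B(0,2),\qquad F_j=P_j^{-1}(F)\cap B(0,2).$$
Then $\Delta u_j(H)=r_j^{-n}\sigma(P_j(H))$ for Borel sets $H\subset B(0,2)$. Moreover $u_j(\ee)\geq b$, and $u_j\leq\frac13\dist(\cdot,F_j)$ by \eqref{growth}. Since $0\in F_j$, it follows that $3b\leq\dist(\ee,F_j)\leq1$.

Let $\widetilde u_j$ be the Poisson modification of $u_j$ in $B=B(\ee,b)$. For $y\in\overline B$ we have $\dist(y,F_j)\geq2b$, and so
$$\widetilde u_j(y)\leq\sup_{\overline B}u_j\leq\tfrac13\bigl(\dist(y,F_j)+2b\bigr)\leq\dist(y,F_j).$$
Thus $0\leq\widetilde u_j\leq\dist(\cdot,F_j)$ in all of $B(0,2)$. Since $\widetilde u_j(\ee)\geq b$, Harnack's inequality gives $\rho=\rho(n,b)\in(0,b/2)$ such that $\widetilde u_j\geq\rho$ on $B(\ee,b/2)$. We may therefore apply Lemma \ref{key}, with this $\rho$, to $\widetilde u_j$ and the compact set $K=F_j\cap\overline Q$. We obtain Lipschitz graphs $\Gamma_j$ and a constant $c>0$ independent of $j$ such that
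$$c\leq\Delta\widetilde u_j(B(0,2)\setminus F_j)+\Delta\widetilde u_j(F_j\cap\Gamma_j).$$
The functions $\widetilde u_j$ and $u_j$ agree outside $\overline B\subset B(0,2)\setminus F_j$. By Lemma \ref{mass}, neither term changes when $\widetilde u_j$ is replaced by $u_j$. Hence
$$c\leq r_j^{-n}\,\sigma(B(x_0,2r_j)\setminus F)+r_j^{-n}\,\sigma(F\cap P_j(\Gamma_j)).$$
The last term is zero, because $F\subset S\setminus R$ and $P_j(\Gamma_j)$ is a Lipschitz graph. The first tends to zero by \eqref{small}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $E\subset\pom$. Polar sets have zero $\HH^n$ measure \cite[Chapter 5]{AG}. So we may also assume that $\pom$ is not polar, and then $\Omega$ has a Green function $G$ with pole $p$. Extend $G$ by zero outside $\Omega$, and let $u$ be its upper semicontinuous regularization. It is classical that
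\begin{equation}
\label{green}
\begin{gathered}
u\geq0\ \text{ is subharmonic and }\ \Delta u=\omega\ \text{ in }\R^{n+1}\setminus\{p\},\\
u=0\ \text{ on $\pom$ outside a polar set.}
\end{gathered}
\end{equation}
To recall why, exhaust $\Omega$ by smooth bounded domains containing $p$, with harmonic measures $\omega_k$ and Green functions $G_k$ extended by zero. Away from $p$ the functions $G_k$ are subharmonic and locally uniformly bounded, $\Delta G_k=\omega_k$ by Green's formula, and $G_k\uparrow G$. By the Brelot--Cartan convergence theorem, $u$ is subharmonic there and equals $G$ outside a polar set. Finally $\omega_k\to\omega$ vaguely, so $\Delta u=\omega$. See \cite[Chapters 5 and 6]{AG}.

By \eqref{green}, \eqref{dens} and the hypothesis $\omega|_E\ll\HH^n|_E$, we have $u(x)=0$ and $0<\theta^*_\omega(x)<\infty$ for $\omega$-almost every $x\in E$. Theorem \ref{sub}, with $U=\R^{n+1}\setminus\{p\}$, shows that $\omega|_E$ is $n$-rectifiable.
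\end{proof}

\end{document}
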